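# The Kudla–Rapoport formula at a ramified prime for every vertex level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Kudla–Rapoport formula on the splitting models of ramified unitary Rapoport–Zink spaces, in odd residue characteristic. It holds in every dimension, for the stabilizer of any vertex lattice, and for any mixture of $\mathcal Z$- and $\mathcal Y$-divisors. All correction coefficients are given in closed form. The self-dual case is the conjecture of He, Shi and Yang for Krämer models.

## 1. Introduction

### 1.1. Setting

Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, $p$ odd, with rings of integers $O\supset O_0$, residue field $\mathbb F_q$ and quadratic character $\chi_F$. Fix a uniformizer $\pi$ with $\pi_0=\pi^2\in F_0$. Let $\breve O$ be the ring of integers of the completed maximal unramified extension $\breve F$, with residue field $\mathbb F$.

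For a hermitian form we write $Q(x)=(x,x)$, and $L^\sharp$ for the dual of a lattice $L$. Haar measures satisfy $\operatorname{vol}(L)\operatorname{vol}(L^\sharp)=1$. Let $H_i$ be the lattice with Gram matrix $\left(\begin{smallmatrix}0&\pi^i\\ \bar\pi^i&0\end{smallmatrix}\right)$.

A *vertex lattice of type $2j$* is a lattice with $\pi\Lambda^\sharp\subset\Lambda\subset\Lambda^\sharp$ and $[\Lambda^\sharp:\Lambda]=q^{2j}$. It is the orthogonal sum of $H_1^j$ and a unimodular lattice, and $Q(\Lambda^\sharp)\subset O_0$. Such lattices exist exactly when $j$ is at most the Witt index, and they form one orbit under the unitary group.

Fix a hermitian space $V$ of dimension $n\ge2$ and a vertex lattice $\mathsf T\subset V$ of type $h=2k$. Let $\mathcal N$ be the associated flat Rapoport–Zink space over $\breve O$. It parametrizes framed supersingular strict $O_0$-modules $X$ with an $O$-action of signature $(n-1,1)$ and a polarization $\lambda$ with $\ker\lambda\subset X[\pi]$ of order $q^h$. Let $\mathcal M\to\mathcal N$ be the splitting model of He–Luo–Shi [HLS1]. For $h=0$ it is the Krämer model.

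Let $\mathcal E$ be the Lubin–Tate $O$-module, with special fibre $\mathbb E$. The space $\mathbb V$ of $O$-linear quasi-homomorphisms from $\mathbb E$ to the framing object is the $n$-dimensional hermitian space not isometric to $V$. For $0\ne x\in\mathbb V$, let $\mathcal Z(x)$ and $\mathcal Y(x)$ be the loci in $\mathcal M$ where $x$ lifts to $\mathcal E\to X$ and where $\lambda x$ lifts to $\mathcal E\to X^\vee$, respectively.

A *marked* vector is a vector labelled $Z$ or $Y$, and $D(z)$ denotes $\mathcal Z(z)$ or $\mathcal Y(z)$ accordingly. A lattice $\Lambda$ *carries* a marked family if the $Z$-marked vectors lie in $\Lambda$ and the $Y$-marked vectors lie in $\Lambda^\sharp$. For a marked basis $\mathbf z$ of $\mathbb V$ put
$$\operatorname{Int}(\mathbf z)=\chi\big(\mathcal M,\mathcal O_{D(z_1)}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\mathcal O_{D(z_n)}\big),$$
$$N_j(\mathbf z)=\#\{\text{vertex lattices of type }2j\text{ in }\mathbb V\text{ carrying }\mathbf z\}.$$

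Let $T$ be a vertex lattice of any rank. Form the product of $n$ factors $T$ or $T^\sharp$, according to the marks, and push its Haar measure forward by the Gram map. Let $\operatorname{Den}(T,\mathbf z)$ be the density of this measure at the Gram matrix of $\mathbf z$. Here the hermitian matrices with entries in $\pi^{-1}O$ have volume one.

If all marks are $Y$ and $\mathbf z$ spans $L$, then $\operatorname{Den}(T,\mathbf z)=\operatorname{vol}(T^\sharp)^n\alpha(T^\sharp,L)$, where $\alpha$ is the usual local density, normalized as in [HSY].

When $T$ has rank $n$, a nonempty nonsingular fibre of the Gram map is a torsor under the unitary group. Its measure is a Haar measure independent of $\mathbf z$, since a change of basis scales the source and target measures equally. Hence
$$\operatorname{Den}(T,\mathbf z)=\mu(T)\cdot\#\{\text{lattices isometric to }T\text{ carrying }\mathbf z\},\tag{1}$$
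where $\mu(T)=\operatorname{vol}(T^\sharp)^n\alpha(T^\sharp,T^\sharp)$. Thus the $N_j$ are normalized central values of densities.

For $i\in\{0,1\}$, the density $\operatorname{Den}(\mathsf T\oplus H_i^s,\mathbf z)$ is a Laurent polynomial in $q^{-s}$ (§5) vanishing at $s=0$. Put
$$\partial_i\!\operatorname{Den}(\mathbf z)=\frac1{\mu(\mathsf T)\log q}\,\frac{d}{ds}\Big|_{s=0}\operatorname{Den}(\mathsf T\oplus H_i^s,\mathbf z).$$
If all marks are $Y$, then $\partial_1\!\operatorname{Den}$ is the customary derived density $2\alpha'(\mathsf T^\sharp,L)/\alpha(\mathsf T^\sharp,\mathsf T^\sharp)$.

### 1.2. Previous results

At ramified primes, formulas were known at three levels.

* **$h=0$.** He–Shi–Yang [HSY] conjectured a formula, with correction coefficients defined by a linear system, and proved it for $n=3$. He–Li–Shi–Yang [HLSY] proved it for all $n$.
* **$h=n$.** Li–Liu [LL] proved a formula without corrections.
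* **$h=n-1$.** Yao [Yao] proved a formula for $\mathcal Y$-divisors. He observed that $\mathcal Z$-divisors require a modification and left that case open.

At unramified primes, Li–Zhang [LZ] proved the original Kudla–Rapoport conjecture. Following work of Cho [Cho] and Cho–He–Zhang [CHZ], Luo [Luo] treated all unramified maximal parahoric levels by a global method.

### 1.3. The result

**Theorem.** *Let $h=2k$ be arbitrary. Let $\mathbf z$ be a basis of $\mathbb V$ with $m$ marks $Z$ and $\ell=n-m$ marks $Y$. Then*
$$\boxed{\ \operatorname{Int}(\mathbf z)=\partial_1\!\operatorname{Den}(\mathbf z)+\kappa_mN_k(\mathbf z)+\sum_{j>k}c_j(\ell)\,N_j(\mathbf z)\ }$$
*where*
$$c_j(\ell)=(-1)^{\ell+j+k}\,\frac{q^{(j-k)(j+k-\ell)}}{1+q^{k-j}},\qquad 
\kappa_m=\begin{cases}(-1)^{n-1}&m\text{ odd and }m>h,\\0&\text{otherwise.}\end{cases}$$

To my knowledge this is new at all levels $0<h<n-1$, and at level $h=n-1$ whenever $m>0$. It contains the three ramified results above. Of those results, the proof uses only the cases $n\le 2$.

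For $h=0$ and $m=0$, the theorem solves the linear system of [HSY, Conjecture 1.1]. In the notation of that paper,
$$c^\epsilon_{n,j}\,\frac{\alpha(\mathcal H^\epsilon_{n,j},\mathcal H^\epsilon_{n,j})}{\alpha(I_n^{-\epsilon},I_n^{-\epsilon})}=(-1)^{n+j}\frac{q^{j(j+1-n)}}{q^j+1}.$$
For $n=3$ this gives their value $c^\epsilon_{3,1}=q^2/(q+1)$. By Lemma 5.2, the Krämer formula can also be written with a single correction:
$$\operatorname{Int}=\partial_0\!\operatorname{Den}+\tfrac12(-1)^{n-1}N_0 .$$

We follow the strategy of Li–Zhang [LZ]: fix $n-1$ vectors and apply the Fourier transform in the last one. The main new ingredient is an exact local modularity formula for every vertical curve (§3). It is proved with Moore determinants and needs no Tate conjecture. Compare the local modularity conjectures of [CHZ, §6] in the unramified case. The other new ingredients are a direct proof of the analytic counterpart, and the determination of the coefficients by Lagrange interpolation (§5).

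**Fourier conventions.** Fix a character $\psi$ of $F_0$ with conductor $O_0$, and put
$$\hat g(y)=\int g(x)\,\psi\big(\operatorname{tr}_{F/F_0}\pi^{-1}(x,y)\big)\,dx .$$
The pairing is alternating, so $\hat{\hat g}=g$. Also $\hat 1_L=\operatorname{vol}(L)1_{L^\sharp}$. The *defect* of a pair $g=(g^Z,g^Y)$ of Schwartz functions on $\mathbb V$ is
$$\Delta g=q^k\,\widehat{g^Z}+g^Y .$$

## 2. Geometric preliminaries

Give $X^\vee$ the $O$-action making $\lambda$ linear. Write $\Pi$ for the action of $\pi\in O$, and $\pi$ for the scalar. For $X'=X$ or $X^\vee$, let $\mathrm{Fil}_{X'}\subset\mathbb D_{X'}$ be the covariant Hodge filtration. We use the following results.

**(G1)** [HLS1, §1]. The space $\mathcal M$ is flat and regular of dimension $n$. The loci $\mathcal Z(x)$ and $\mathcal Y(x)$ are Cartier divisors, possibly empty. The space $\mathcal M$ is closed in the space over $\mathcal N$ of line subbundles $\mathrm{Fil}^0_{X'}\subset\mathrm{Fil}_{X'}$ that are compatible with $\lambda$ and satisfy
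$$(\Pi+\pi)\mathrm{Fil}_{X'}\subset\mathrm{Fil}^0_{X'},\qquad(\Pi-\pi)\mathrm{Fil}^0_{X'}=0 .$$
It is the blow-up of $\mathcal N$ at the *worst points*, cut out by $\pi=0$ and $\mathrm{Fil}_X=\Pi\mathbb D_X$. The exceptional divisor over each worst point is smooth and irreducible. There are no worst points if $h=n$.

**(G2)** [HLS2, §2]. A point of $\mathcal N(\mathbb F)$ is given by a Dieudonné lattice $M\subset\mathbb V\otimes_F\breve F$, which is a vertex lattice of type $h$. The lattice of $X^\vee$ is $M^\sharp$. We have $\operatorname{Lie}X=M/\pi\tau^{-1}M$, where $\tau$ is the Frobenius fixing $\mathbb V$. The point lies on $\mathcal Z(x)$ if and only if $x\in M$, and on $\mathcal Y(y)$ if and only if $y\in M^\sharp$.

The scheme $\mathcal N_{\rm red}$ is a union of projective strata indexed by vertex lattices $\Lambda\subset\mathbb V$. On each stratum, either $\breve\Lambda\subset M\subset\breve\Lambda^\sharp$ throughout, or $\pi\breve\Lambda^\sharp\subset M\subset\breve\Lambda$ throughout. The worst points are the lattices $M=\breve\Lambda$ with $\Lambda$ of type $h$.

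Write $E=\sum E_\Lambda$ for the exceptional divisor. The quotient $(\Pi+\pi)^{-1}\mathrm{Fil}^0_{X'}/\mathrm{Fil}_{X'}$ is a line subbundle of $\operatorname{Lie}X'$ containing the image of $\Pi-\pi$. Call it $\mathcal L_Z$ for $X'=X$ and $\mathcal L_Y$ for $X'=X^\vee$.

**Lemma 2.1.**

1. *$\mathcal O(\mathcal Z(x))\cong\mathcal L_Z$ on $\mathcal Z(x)$, and $\mathcal O(\mathcal Y(y))\cong\mathcal L_Y$ on $\mathcal Y(y)$.*
2. *$E$ is the zero scheme of $\Pi-\pi$ on $\operatorname{Lie}X$, and $\mathcal O(E)\cong\mathcal L_Z\otimes\mathcal L_Y$ on $E$.*
3. *The number $\eta_m=\deg_{E_\Lambda}c_1(\mathcal L_Z)^mc_1(\mathcal L_Y)^{n-1-m}$ is $(-1)^{n-1}$ for $m\ge h$, and $0$ for $m<h$.*

*Proof.* (1) This is Howard's argument [Ho]. Let $I$ be the ideal of $\mathcal Z(x)$. By Grothendieck–Messing theory, modulo $I^2$ the divisor is the zero scheme of the map $\mathrm{Fil}_{\mathcal E}\to\operatorname{Lie}X$ induced by $x$. The trivial line bundle $\mathrm{Fil}_{\mathcal E}$ equals $(\Pi-\pi)\mathbb D_{\mathcal E}$. So this map lands in $\mathcal L_Z$ and generates $\mathcal L_Z\otimes I/I^2$. The case of $\mathcal Y$ is the same.

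(2) The trace of $\Pi-\pi$ on $\operatorname{Lie}X$ is $-2\pi$. Its vanishing is therefore equivalent to $\pi=0$ and $\mathrm{Fil}_X=\Pi\mathbb D_X$. Its transpose is $-(\Pi+\pi)$ on $\mathrm{Fil}_{X^\vee}$. Hence it factors through a map $(\mathrm{Fil}^0_{X^\vee})^{-1}\to\mathcal L_Z$ with divisor $E$. On $E$, multiplication by $\Pi$ identifies $\mathcal L_Y$ with $\mathrm{Fil}^0_{X^\vee}$.

(3) The pair $(\mathcal L_Z,\mathcal L_Y)$ embeds $E_\Lambda$ in $\mathbb P(\breve\Lambda/\pi)\times\mathbb P(\breve\Lambda^\sharp/\pi)$, and $\lambda\mathcal L_Z\subset\mathcal L_Y$. Write $\Lambda=Oe\oplus T_1$ with $Q(e)$ a unit. Let $\bar{\mathcal E}$ be $\mathcal E$ with the conjugate action.

The $\breve O$-point $\bar{\mathcal E}\times(\mathcal E\otimes T_1)$ meets $E_\Lambda$. There $\mathcal L_Z=\operatorname{Lie}\bar{\mathcal E}$, on which $\lambda$ is an isomorphism. By irreducibility, $E_\Lambda$ is the closure of the graph of the linear projection $\lambda$, which has rank $n-h$. So the product of $n-1-m$ hyperplane classes from the second factor and $m$ from the first has degree $1$ if $n-1-m<n-h$, and degree $0$ otherwise. ∎

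From now on $\mathbf z^\flat$ denotes a marked basis of a nondegenerate hyperplane $V^\flat\subset\mathbb V$, and $L^\flat$ is its $O$-span. Write
$$\mathbb V=V^\flat\oplus W,\qquad V=V^\flat\oplus W',\qquad z=z^\flat+z^\perp .$$

Only finitely many vertex lattices in $\mathbb V$ or $V$ satisfy $\pi L^\flat\subset\Lambda^\sharp$. Indeed, every $y\in\Lambda^\sharp$ then has $(y,\pi^2L^\flat)\subset O$ and $Q(y)\in O_0$, and these conditions bound $y$.

**Lemma 2.2.**

1. *The intersection $S=\bigcap_{z\in\mathbf z^\flat}D(z)$ is the completion of a proper $\breve O$-scheme with finite étale generic fibre. Let $\Gamma_{\rm hor}$ be the sum of its horizontal components. There is a $1$-cycle $\Gamma=\Gamma_{\rm hor}+\Gamma_{\rm ver}$, with $\Gamma_{\rm ver}$ on $S_{\rm red}$, such that*
$$\chi\Big(\mathcal M,\ \mathcal O_D\otimes^{\mathbb L}\bigotimes^{\mathbb L}_{z\in\mathbf z^\flat}\mathcal O_{D(z)}\Big)=\Gamma\cdot D$$
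*for every effective Cartier divisor $D$ containing no component of $\Gamma_{\rm hor}$.*
2. *$\operatorname{Int}(\mathbf z)$ is finite and depends only on $m$ and the scheme $\bigcap D(z_i)$. In particular it is locally constant in $\mathbf z$. If all marks agree, it depends only on the lattice spanned.*

*Proof.* (1) By the preceding remark $S$ meets finitely many strata, so $S_{\rm red}$ is proper.

Let $R$ be a completed local ring of $S/\pi$ at a closed point. At every geometric point of $\operatorname{Spec}R$, the group $X$ is isogenous to the product of $\mathbb E^{n-1}$ and a group of relative height two with $F$-action. So it is isoclinic. For isoclinic groups over such a ring, a $p$-power multiple of any homomorphism over the residue field lifts [OZ, §3]. Thus the framing and its inverse become isogenies over $R$ after multiplication by some $p^c$. That locus in $\mathcal M/\pi$ is a scheme [RZ, Ch. 2], so an ideal of definition is nilpotent in $R$. Hence $S/\pi$ is a proper scheme (compare [LZ, Lemma 5.1.1]).

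On the generic fibre, the period map to $\mathbb P^{n-1}$ is étale [RZ, Prop. 5.17] and sends $D(z)$ into the hyperplane defined by $z$. These $n-1$ hyperplanes meet in a reduced point. So the generic fibre of $S$ is finite étale. Thus $S$ is glued from a finite flat $\breve O$-scheme and some $S/\pi^N$.

Let $I$ be the ideal of $S$. Its normal cone $\operatorname{Spec}\bigoplus I^a/I^{a+1}$ has dimension at most $n$ and embeds in the bundle $\mathcal V=\bigoplus\mathcal O(D(z))|_S$. Filter the Koszul complex $\bigotimes^{\mathbb L}\mathcal O_{D(z)}$ by powers of $I$, as in [Se, IV.A.3]. This shows that in the Grothendieck group of coherent sheaves on $S$,
$$\Big[\bigotimes\nolimits^{\mathbb L}\mathcal O_{D(z)}\Big]=\text{the derived restriction of }[\mathcal O_{\rm cone}]\text{ to the zero section of }\mathcal V.\tag{2}$$

Over the generic fibre the cone is all of $\mathcal V$. So $[\mathcal O_{\rm cone}]$ is the pullback of $\Gamma_{\rm hor}$ plus a class of dimension at most $n$ on the special fibre of $\mathcal V$. Since $\mathcal V$ has rank $n-1$, the latter is the pullback of a class of dimension at most one [Fu, Prop. 1.9 and Ex. 15.1.5]. This gives $\Gamma$.

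(2) We have $\mathcal Z(x)\subset\mathcal Y(x)\subset\mathcal Z(\pi x)$. So $\bigcap D(z_i)$ does not change when the $z_i$ are modified by elements of $\pi\sum Oz_i$. We may therefore assume that the first $n-1$ vectors form a $\mathbf z^\flat$. The signature condition prevents $D(z_n)$ from containing a component of $\Gamma_{\rm hor}$, which gives finiteness.

Formula (2) holds for $n$ divisors as well. Its right side is the alternating sum of the classes $\wedge^b\mathcal V^\vee\otimes I^a/I^{a+1}$ over $a+b\le N$, for $N$ large. By Lemma 2.1(1), $\mathcal V\cong\mathcal L_Z^{\oplus m}\oplus\mathcal L_Y^{\oplus\ell}$. ∎

For a $1$-cycle $\Gamma$, let $I_\Gamma$ be the pair of functions $\big(\Gamma\cdot\mathcal Z(x),\ \Gamma\cdot\mathcal Y(y)\big)$.

## 3. Local modularity for vertical curves

**Proposition 3.1.** *Let $C$ be a smooth connected projective curve over $\mathbb F$ mapping to $\mathcal M$. Then $I_C$ extends to a pair of Schwartz functions, and*
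$$\Delta I_C=\sum_\Lambda (C\cdot E_\Lambda)\,1_{\Lambda^\sharp}.$$

*Proof.* If $C$ maps into $E_\Lambda$, then $I_C=(\deg\mathcal L_Z\cdot1_\Lambda,\ \deg\mathcal L_Y\cdot1_{\Lambda^\sharp})$, and Lemma 2.1(2) applies. Assume that $C$ does not map into $E$.

*Step 1: reduction to linear algebra.* Let $A$ be the largest and $B$ the smallest lattice in $\mathbb V$ with $\breve A\subset M_c\subset\breve B$ for all $c\in C(\mathbb F)$. By (G2), $\pi B\subset A$. Put $\Omega=B/A$, of dimension $r$ over $\mathbb F_q$, and $\Omega_C=\Omega\otimes\mathcal O_C$. Let $\Phi$ raise coordinates to the $q$-th power.

As $C$ is reduced, $\mathbb E\otimes A\to X\to\mathbb E\otimes B$ are homomorphisms over $C$. The map $\Omega_C\to\operatorname{Lie}X$ given by $x\mapsto\operatorname{Lie}(\pi x)$ has fibres
$$\pi:\breve B/\breve A\to M_c/\pi\tau^{-1}M_c .$$
It has constant rank. Its kernel is a subbundle $U$, of rank $d$ say, with fibres $\tau^{-1}M_c/\breve A$. Note that $\operatorname{vol}(A)=q^{-k-d}$.

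The Frobenius twist $U^{(q)}\subset\Omega_C$ has fibres $M_c/\breve A$. Checking on fibres, we see that $\Pi$ factors as
$$\operatorname{Lie}X\twoheadrightarrow U^{(q)}\to\Omega_C/U\hookrightarrow\operatorname{Lie}X,\tag{3}$$
with first map induced by $X\to\mathbb E\otimes B$.

For $x\notin B$, the divisor $\mathcal Z(x)$ misses $C$. For $x\in B$, its pullback is the locus where $\pi x$ factors through $\pi:\mathbb E\to\mathbb E$, that is, through the $q$-Frobenius.

An $O_0$-linear homomorphism of strict formal modules factors through the $q$-Frobenius exactly when its derivative vanishes. Indeed, after factoring out the $p^a$-Frobenius with $1<p^a<q$, the derivative is killed by $\zeta^{p^a}-\zeta$ for all $\zeta\in\mathbb F_q$, so it vanishes again. Therefore the pullback of $\mathcal Z(x)$ is the zero scheme of the section $x$ of $\Omega_C/U$.

The same statements hold for $X^\vee$ and $\mathcal Y$, with $\Omega^*=A^\sharp/B^\sharp$ and $U^\perp$ in place of $\Omega$ and $U$.

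*Step 2: a cyclic vector.* By the choice of $A$ and $B$, the generic fibre of $U$ contains no nonzero $\mathbb F_q$-rational vector and lies in no rational hyperplane. Since $\Pi$ has generic rank one, (3) shows that $U+\Phi U$ has generic rank $d+1$.

Work over the perfect closure of $\mathbb F(C)$. The dimension of $U\cap\Phi^{-1}U\cap\dots\cap\Phi^{-i}U$ drops by at most one at each step. So there is $\omega\ne0$ with $\omega,\Phi\omega,\dots,\Phi^{d-1}\omega\in U$.

The span of all the $\Phi^i\omega$ is $\Phi$-stable, hence rational, hence not contained in $U$. It follows that these $d$ vectors form a basis of $U$. The span then contains $U$, so it is the whole space.

Both sides of the proposition scale by the degree under finite covers, so we may assume $\omega\in\Omega\otimes\mathbb F(C)$. Then $y(\omega)\ne0$ for all nonzero $y\in\Omega^*$. Let $U_i\subset\Omega_C$ be the subbundle generically spanned by $\omega,\dots,\Phi^{i-1}\omega$. By (3) and its analogue for $X^\vee$,
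$$U=U_d,\qquad\mathcal L_Z|_C=U_{d+1}/U_d,\qquad\mathcal L_Y|_C=(U_d/U_{d-1}^{(q)})^\vee.\tag{4}$$

*Step 3: local multiplicities.* Fix $c\in C(\mathbb F)$. Refine the filtration of $\Omega^*$ by $\operatorname{ord}_c y(\omega)$ to a full flag. We obtain a flag $0=\Omega_0\subset\dots\subset\Omega_r=\Omega$ and integers $a_1\le\dots\le a_r$ with
$$\operatorname{ord}_cy(\omega)=a_b\quad\text{for }y\in\Omega_{b-1}^\perp\setminus\Omega_b^\perp .$$
Put $a_0=a_{r+1}=0$ and $\delta_b=a_{b+1}-a_b$. These numbers vanish for almost all $c$.

Take any basis $e_1,\dots,e_r$ adapted to the flag, with dual basis $y_1,\dots,y_r$. The coordinate of $\omega\wedge\dots\wedge\Phi^{i-1}\omega$ indexed by $b_1<\dots<b_i$ is a Moore determinant. Up to a nonzero constant, it is the product of $y(\omega)$ over representatives $y$ of the lines in $\langle y_{b_1},\dots,y_{b_i}\rangle$. Its order is therefore $\sum_l q^{i-l}a_{b_l}$. The least such order is
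$$u_i=\sum_{b=1}^iq^{i-b}a_b,\qquad\text{and}\qquad\deg U_i=\sum_cu_i .$$

The order of $e_i$ in $\Omega_C/U$ is the least order of a $d$-fold coordinate omitting $i$, minus $u_d$. The order of $y_i$ in $\Omega^*_C/U^\perp$ is the least order of one containing $i$, minus $u_d$. These orders are, respectively,
$$\sum_{b=i}^dq^{d-b}\delta_b\qquad\text{and}\qquad\sum_{b=d}^{i-1}\delta_b .$$

Every nonzero vector of $\Omega$ or $\Omega^*$ belongs to some adapted basis. Let $A_b\subset B$ be the preimage of $\Omega_b$; it depends on $c$. We obtain
$$I^Z_C=\sum_c\sum_{b=0}^dq^{d-b}\delta_b1_{A_b},\qquad I_C^Y=\sum_c\sum_{b=d}^r\delta_b1_{A_b^\sharp}.\tag{5}$$
These formulas also hold on $A$ and on $B^\sharp$, where $C$ maps into the divisor. There the right sides are $\sum_c(u_{d+1}-u_d)$ and $-\sum_ca_d$. By (4), these equal $\deg\mathcal L_Z$ and $\deg\mathcal L_Y$, as Lemma 2.1(1) requires.

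By (3) and Lemma 2.1(2), the multiplicity of $E$ at $c$ is the order of the map $(U_d/U_{d-1})^{(q)}\to U_{d+1}/U_d$. Evaluating on $\Phi^d\omega$, we find that it is
$$(u_{d+1}-u_d)-q(u_d-u_{d-1})=\delta_d .$$
If $\delta_d>0$, only one $d$-fold coordinate has least order. Then $U_c=\Omega_d\otimes\mathbb F$, so $c$ maps into $E_{A_d}$.

*Step 4: the Fourier transform.* Since $\operatorname{vol}(A_b)=q^{b-d-k}$, formula (5) gives
$$\Delta I_C=\sum_c\delta_d1_{A_d^\sharp}+\sum_c\sum_{b=0}^r\delta_b1_{A_b^\sharp}.$$
The first sum is the asserted expression. The second vanishes on $B^\sharp$ and outside $A^\sharp$. At any other $y$ it equals $\sum_c\operatorname{ord}_cy(\omega)=0$. ∎

## 4. Horizontal curves

For a Schwartz function $\theta$ on $V^\flat$ and $i\ge0$, define a Schwartz function $K_i\theta$ on $\mathbb V$ by
$$\widehat{K_i\theta}(y)=q^{-i}\,\hat\theta(y^\flat)\,1_{\pi_0^{-i}O_0}(Q(y)).$$
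For large $i$ we have $K_i\theta=\theta\otimes1_{\pi^iW_0}$, where $W_0\subset W$ is the unimodular lattice. So
$$G\theta=\tfrac12K_0\theta+\sum_{i\ge1}K_i\theta$$
is a locally finite sum on $\mathbb V\setminus V^\flat$. We apply $G$ to pairs componentwise.

Let $\mathfrak T$ be the finite set of vertex lattices of type $h$ in $V$ that carry $\mathbf z^\flat$. For $\mathfrak o\subset\mathfrak T$ put
$$\theta_{\mathfrak o}=\sum_{T\in\mathfrak o}\big(1_{T\cap V^\flat},\ 1_{T^\sharp\cap V^\flat}\big).$$

We need three known computations. In each of them $\mathbb V$ is anisotropic, with unique vertex lattice $\Lambda_0=\{x:Q(x)\in O_0\}$. Let $\nu(L)$ be the number of lattices between $L$ and $\Lambda_0$. If $\Lambda_0/L\cong O/\pi^a\oplus O/\pi^b$ with $a\le b$, then $\nu(L)=\sum_{i=0}^aq^i(a+b+1-2i)$.

* **(R1)** For $n=1$, the space is $\operatorname{Spf}\breve O$, and $\mathcal Z(x)$ has length $\sum_{i\ge0}1_{\pi^i\Lambda_0}(x)$ [Gr].
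* **(R2)** For $n=2$, $h=0$ and $L\subset\Lambda_0$, we have $\operatorname{Int}(L)=2\nu(L)-\operatorname{length}(\Lambda_0/L)-2$ [Shi, Thm. 1.2]. If $Q(e)$ is a unit, $E$ has multiplicity $t+1$ in $\mathcal Z(\pi^te)$ [HSY, Prop. 3.2].
* **(R3)** For $n=h=2$, the reduced locus is finite, and with marks $Y$ we have $\operatorname{Int}(L)=2\nu(L)$ [LL, §§2.2–2.5].

**Proposition 4.1.** *The pair $I_{\Gamma_{\rm hor}}-G\theta_{\mathfrak T}$ extends to a pair of Schwartz functions with defect $\sum_\Lambda(\Gamma_{\rm hor}\cdot E_\Lambda)1_{\Lambda^\sharp}$.*

*Proof.* *Step 1: Tate modules.* We argue as in [LZ, §4]. Consider a horizontal curve over whose normalization $V^\flat\subset\operatorname{Hom}_O(\mathcal E,X)\otimes\mathbb Q$. The lattice $T=\operatorname{Hom}_O(T_p\mathcal E,T_pX)$ is a vertex lattice of type $h$, with dual $\operatorname{Hom}_O(T_p\mathcal E,T_pX^\vee)$.

The group $X$ is isogenous to $\mathcal E^{n-1}\times\bar{\mathcal E}$. So, up to a common scalar, the complements of $V^\flat$ in $\mathbb V$ and in $T\otimes F$ are the conjugate-linear parts of two quaternion algebras. The first is the division algebra $\operatorname{End}_{O_0}(\mathbb E)\otimes\mathbb Q$, and the second is the split algebra $\operatorname{End}_{O_0}(T_p\mathcal E)\otimes\mathbb Q$. Hence $T\otimes F\cong V^\flat\oplus W'$.

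Thus the curve determines an orbit of lattices in $V$ under the norm-one group $F^1=\mathrm U(W')$. By Tate's theorem on homomorphisms, the curve lies in $S$ exactly when $T$ carries $\mathbf z^\flat$. So $\Gamma_{\rm hor}=\sum\Gamma_{\mathfrak o}$ over the $F^1$-orbits $\mathfrak o\subset\mathfrak T$. We prove the assertion for each pair $\Gamma_{\mathfrak o}$, $\theta_{\mathfrak o}$.

*Step 2: reduction to rank at most two.* Take $T\in\mathfrak o$ and a generator $w$ of $T^\sharp\cap W'$. If $w\notin T$, it is nonzero in the symplectic space $T^\sharp/T$, so it lies in an orthogonal summand $H_{-1}$ of $T^\sharp$. If $w\in T$, it is nonzero in the quadratic space $T/\pi T^\sharp$. Then either $Q(w)$ is a unit, or $w$ lies in an orthogonal summand $H_0$ of $T$.

In all cases $T=T_0\oplus T_1$ with $T_1\subset V^\flat$, where $T_0$ is

* (a) a unimodular line,
* (b) $H_0$, with $Q(w)$ not a unit, or
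* (c) $H_1$.

By Tate's theorem, the curves of $\Gamma_{\mathfrak o}$ are exactly the products $X_0\times(\mathcal E\otimes T_1)$. Here $X_0$ runs over the curves with orbit $F^1T_0$ on the Rapoport–Zink space for $T_0$. The space of special homomorphisms of the latter is $T_1^\perp\subset\mathbb V$, which is anisotropic.

The $Z$-components of $I_{\Gamma_{\mathfrak o}}$ and $G\theta_{\mathfrak o}$ are those for $T_0$ tensored with $1_{T_1}$. The $Y$-components are tensored with $1_{T_1^\sharp}$. For $G$, this uses $Q(T_1^\sharp)\subset O_0$. So the defect is tensored with $1_{T_1^\sharp}$. The intersection number with $E$ is unchanged, by Lemma 2.1(2). We may therefore assume $T=T_0$, where in rank one $E$ means the zero scheme of $\Pi-\pi$.

*Step 3: case (a).* Here $K_i1=1_{\pi^i\Lambda_0}$. By (R1) the difference is $(\frac121_{\Lambda_0},\frac121_{\Lambda_0})$, with defect $1_{\Lambda_0}$. Also $\Gamma_{\mathfrak o}\cdot E=1$, because $\Pi-\pi=-2\pi$.

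*Step 4: cases (b) and (c).* Choose an orthogonal basis $e\in V^\flat$, $e'\in W$ of $\Lambda_0$. Write $T^\sharp\cap V^\flat=\pi^tOe$. Then $t\ge1$ in case (b), and $t\ge0$ in case (c).

Primitive vectors of equal norm in $H_i$ are conjugate [HSY, Lemma A.1], so $t$ determines $\mathfrak o$. Thus $\Gamma_{\mathfrak o}$ is the horizontal part of $\mathcal Y(\pi^te)-\mathcal Y(\pi^{t-1}e)$.

The projection of $T^\sharp$ to $V^\flat$ is $(T\cap V^\flat)^\sharp$. It contains $T^\sharp\cap V^\flat$ with colength $2t$ in case (b), and $2t+1$ in case (c). The stabilizer of $T$ in $F^1$ is the congruence subgroup of that level. Hence $|\mathfrak o|=2q^t$ in both cases.

Put $L_i=\pi^tOe+\pi^i\Lambda_0$ and $\sigma_t=\sum_{i\ge0}q^{\min(i,t)}1_{L_i}$. The lattices $L'\subset\Lambda_0$ with $L'\cap Fe=\pi^tOe$ are $\langle\pi^te,\pi^be'+ue\rangle$, with $b\ge0$ and $u\in O/\pi^t$. Counting those that contain $y$ gives
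$$\nu\langle\pi^te,y\rangle-\nu\langle\pi^{t-1}e,y\rangle=\sigma_t(y).$$
On the other hand, $K_i(q^t1_{\pi^tOe})$ has Fourier transform $q^{-i}1_{L_i^\sharp}$, so it equals $q^{\min(i,t)}1_{L_i}$. Hence
$$G(2q^t1_{\pi^tOe})=2\sigma_t-1_{\Lambda_0}.$$

In case (b), (R2) gives $\mathcal Z(\pi^te)-\mathcal Z(\pi^{t-1}e)=\Gamma_{\mathfrak o}+E$, and this divisor meets $\mathcal Z(y)$ in degree $2\sigma_t(y)-1_{\Lambda_0}(y)$. By Lemma 2.1, $E\cdot\mathcal Z(y)=-1_{\Lambda_0}(y)$ and $E^2=-2$. So $I_{\Gamma_{\mathfrak o}}=(2\sigma_t,2\sigma_t)$ and $\Gamma_{\mathfrak o}\cdot E=2$. The difference $I_{\Gamma_{\mathfrak o}}-G\theta_{\mathfrak o}$ is $(1_{\Lambda_0},1_{\Lambda_0})$, with defect $2\cdot1_{\Lambda_0}$, as required.

In case (c), $E$ is empty, special divisors have no vertical part by Lemma 2.2, and $\mathcal Z(x)=\mathcal Y(x/\pi)$. By (R3),
$$I_{\Gamma_{\mathfrak o}}=\big(2q^{-1}(\sigma_{t+1}-1_{\Lambda_0}),\ 2\sigma_t\big),\qquad G\theta_{\mathfrak o}=\big(q^{-1}(2\sigma_{t+1}-1_{\Lambda_0}),\ 2\sigma_t-1_{\Lambda_0}\big).$$
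The difference $(-q^{-1}1_{\Lambda_0},1_{\Lambda_0})$ has defect zero. ∎

## 5. Local densities

We first prove polynomiality, in a slightly more general form. Let $\mathbf z$ be a finite marked family spanning a nondegenerate space, with a fixed basis of Gram matrix $\mathbf G$. Let $\mathcal A(T)$ be the lattice of linear maps $\iota$ into $T\otimes F$ such that $T$ carries $\iota\mathbf z$. Define $\operatorname{Den}(T,\mathbf z)$ using $\mathcal A(T)$ and the Gram map.

The lattice $\mathcal A(T)$ is stable under an open group of changes of basis that does not depend on $T$. So the density is constant on a fixed neighbourhood of $\mathbf G$. By Fourier inversion,
$$\operatorname{Den}(T,\mathbf z)=\int_{\mathcal B}\psi(-\operatorname{tr}b\mathbf G)\,g_T(b)\,db,\qquad g_T(b)=\int_{\mathcal A(T)}\psi(\operatorname{tr}b\operatorname{Gram}\iota)\,d\iota,\tag{6}$$
where $\mathcal B$ is a lattice of hermitian matrices independent of $T$.

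The function $g_T$ is locally constant and multiplicative in orthogonal sums. For $T=H_i$, the phase is bilinear in the two isotropic coordinates, so $g_{H_i}(b)$ is a power of $q$. Hence $\operatorname{Den}(\mathsf T\oplus H_i^s,\mathbf z)$ is a Laurent polynomial in $q^{-s}$, for $s\ge0$.

**Proposition 5.1.** *Fix $i\in\{0,1\}$. Let $J$ be the pair of functions $z\mapsto\partial_i\!\operatorname{Den}(\mathbf z^\flat,z)$, with $z$ marked $Z$ and $Y$ respectively. Then $J-G\theta_{\mathfrak T}$ extends to a pair of Schwartz functions with defect zero.*

*Proof.* Put $\mathsf T_s=\mathsf T\oplus H_i^s$. It has type $2k_s$, where $k_s=k+is$. It spans $V_s=V^\flat\oplus W_s$, where $W_s$ is the sum of $W'$ and $s$ hyperbolic planes. For a Schwartz function $\varphi$ on $V_s$ and $z\in\mathbb V\setminus V^\flat$, put
$$R\varphi(z)=\int_{F_0}\int_{W_s}\varphi(z^\flat+w)\,\psi\big(b(Q(w)-Q(z^\perp))\big)\,dw\,db .$$
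The outer integral stabilizes. It gives the density at $Q(z^\perp)$ of the pushforward of $\varphi(z^\flat+w)\,dw$ under $Q$.

*Step 1: integrating out the first $n-1$ vectors.* Consider the isometric embeddings $\iota:V^\flat\to V_s$ such that $\mathsf T_s$ carries $\iota\mathbf z^\flat$. They form finitely many $\mathrm U(\mathsf T_s)$-orbits. By Witt's theorem, a representative $\iota$ can be moved to the inclusion. This moves $\mathsf T_s$ to a lattice $T_\iota$. Integration in stages gives
$$\mu(\mathsf T)^{-1}\operatorname{Den}(\mathsf T_s,(\mathbf z^\flat,z))=R\varphi_s^\bullet(z),\qquad(\varphi^Z_s,\varphi_s^Y)=\sum_\iota m_\iota(1_{T_\iota},1_{T_\iota^\sharp}).\tag{7}$$
Here $\bullet$ is the mark of $z$, and $m_\iota$ is the measure of the orbit times a constant independent of $s$. Both functions are supported on $Q^{-1}(O_0)$, and $\widehat{\varphi^Z_s}=q^{-k_s}\varphi_s^Y$.

Let $\theta_s^\bullet=\varphi^\bullet_s|_{V^\flat}$. Up to that constant, $\theta_s^\bullet(u)$ is the density of the marked family $(\mathbf z^\flat,u)$, so it is a Laurent polynomial in $q^{-s}$. All the $\theta_s^\bullet$ lie in one finite-dimensional space, since they are invariant under $\pi L^\flat$ and supported on its dual.

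Formula (7) also holds for $z\in V\setminus V^\flat$. Take $s=0$ and $z^\perp\in W'$ small. The pushforward of Haar measure on $W'$ under $Q$ has density $2$ on its image. Comparing with (1) gives
$$2(\theta_0^Z,\theta_0^Y)=\theta_{\mathfrak T}.\tag{8}$$

*Step 2: a formula for $R$.* Suppose that $\varphi$ and $\hat\varphi$ are supported on $Q^{-1}(O_0)$. Put $\theta=\varphi|_{V^\flat}$ and $\theta'=\hat\varphi|_{V^\flat}$. We claim
$$R\varphi=\widehat{K_0\theta'}-\sum_{a\ge0}q^{-(2a+1)s}(K_a\theta-K_{a+1}\theta).\tag{9}$$

For $b\in O_0$ we may replace $\psi(bQ(w))$ by $\psi(-bQ(z^\flat))$. This range of $b$ contributes $1_{O_0}(Q(z))\,\widehat{\theta'}(z^\flat)$, which is the first term.

For $b\notin O_0$ put $c=(\pi_0b)^{-1}\in O_0$. Completing the square shows that the Fourier transform of $\psi(bQ)$ on a hermitian space $U$ is $\gamma_U(b)\psi(cQ)$. The constant $\gamma_U(b)$ is multiplicative in $U$. For a line containing a vector of unit norm $u$, it is the Gauss integral
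$$\chi_F(ub)|b|^{-1}\mathfrak g,\qquad\text{where }\mathfrak g^2=\chi_F(-1)q .$$
Since $W'\not\cong W$, we get $\gamma_{W_s}(b)\gamma_W(-b)=-(q|b|^{-2})^{s+1}$.

Now transform the inner integral of $R\varphi$ as a function of $z\in\mathbb V$, and use Parseval's formula on $W_s$. The result is
$$\gamma_{W_s}(b)\gamma_W(-b)\,\psi(-cQ(y^\perp))\int_{W_s}\hat\varphi(y^\flat+w)\psi(cQ(w))\,dw .$$
By the support condition on $\hat\varphi$, this equals
$$-(q|b|^{-2})^{s+1}\,\hat\theta(y^\flat)\,\psi(-cQ(y)).$$
We have $dc=q|b|^{-2}db$, and $q|b|^{-2}=q^{-2a-1}$ when $c\in\pi_0^aO_0^\times$. Integrating over this set gives the Fourier transform of the $a$-th term of (9).

*Step 3: differentiation.* Put $u_s=q^{-k_s}\widehat{K_0\theta^Y_s}-K_0\theta_s^Z$. By (9), on $\mathbb V\setminus V^\flat$,
$$(R\varphi^Z_s,R\varphi_s^Y)=(u_s,-q^{k_s}\hat u_s)+\sum_{a\ge0}(1-q^{-(2a+1)s})(K_a-K_{a+1})(\theta^Z_s,\theta^Y_s).$$
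The left side vanishes at $s=0$, so $u_0=0$. Apply $(\log q)^{-1}d/ds$ at $s=0$. The first term gives a Schwartz pair $(u',-q^k\widehat{u'})$, which has defect zero. The sum gives $2G(\theta_0^Z,\theta_0^Y)$, which is $G\theta_{\mathfrak T}$ by (8). ∎

In the next lemma, $c_j(n)$ is given by the formula in the Theorem for all $j\ge0$.

**Lemma 5.2.** *If all marks are $Y$, then $\partial_0\!\operatorname{Den}-\partial_1\!\operatorname{Den}=\sum_{j\ge0}c_j(n)N_j$.*

*Proof.* Let $L$ be the lattice spanned by $\mathbf z$. For a hermitian lattice $N$, let $\bar g(N)$ be the mean of $\psi\circ Q$ on $N$. Formula (6) becomes
$$\alpha(T^\sharp,L)=\int_{\mathcal B}\psi(-\operatorname{tr}b\mathbf G)\,\bar g(T^\sharp\otimes L_b)\,db,$$
where $L_b$ is the rank $n$ hermitian lattice defined by $b$.

We have $\bar g(H_a)=\min(1,q^{a+1})$. For a line, $\bar g(\langle\beta\rangle)$ is $1$ if $\beta\in O_0$, and $\chi_F(\beta)|\beta|^{-1}\mathfrak g$ otherwise. Decompose $L_b$ into lines and planes $H_a$ with $a$ odd. Let $d(b)\le n$ be the total rank of the nonintegral blocks. Block by block, for a unit $u$,
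$$\bar g(H_{-1}\otimes L_b)=q^{-d(b)}\bar g(H_0\otimes L_b),\qquad\bar g(\langle u\rangle\otimes L_b)=\chi_F(u)^{d(b)}\bar g(L_b).\tag{10}$$

Let $T_\circ\subset V$ be unimodular, and define a polynomial of degree at most $n$ by
$$\Psi(t)=\int_{\mathcal B}\psi(-\operatorname{tr}b\mathbf G)\,\bar g(T_\circ\otimes L_b)\,t^{d(b)}\,db .$$
To a vertex lattice $T$ of type $2j$ attach the node $\xi=\varepsilon q^{-j}$, with $\varepsilon=1$ if $T\subset V$ and $\varepsilon=-1$ if $T\subset\mathbb V$. Put $a_\xi=\alpha(T^\sharp,T^\sharp)$. The two Witt indices sum to $n-1$, so there are $n+1$ nodes.

By (10), $\Psi(\xi)=\alpha(T^\sharp,L)$. By (1), this is $0$ for $\varepsilon=1$ and $a_\xi N_j$ for $\varepsilon=-1$. Let $\zeta=q^{-k}$ and $P(t)=\prod_\xi(t-\xi)$. Formula (10) and Lagrange interpolation give
$$\partial_0\!\operatorname{Den}-\partial_1\!\operatorname{Den}=\frac{\zeta\Psi'(\zeta)}{a_\zeta}=\sum_{\xi=-q^{-j}}\frac{\zeta}{\zeta-\xi}\cdot\frac{a_\xi/P'(\xi)}{a_\zeta/P'(\zeta)}\,N_j .\tag{11}$$

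By [HSY, proof of Thm. 6.1], $a_\xi=|\mathrm O(T/\pi T^\sharp)|\prod_{i=1}^j(1-q^{-2i})$. If $r$ is the Witt index of $T\otimes F$, the order formula for finite orthogonal groups turns this into
$$a_\xi=q^{\binom{n-2j}2}\prod_{i=1}^j(1-q^{-2i})\prod_{i=1}^{r-j}(1-q^{-i})\prod_{i=0}^{n-1-r-j}(1+q^{-i}).$$
In $P'(\xi)=\prod_{\xi'\ne\xi}(\xi-\xi')$, pair the nodes $\pm q^{-i}$ for $i<j$. This gives the same three products, multiplied by $\varepsilon^n(-1)^jq^{-j(j-1)-j(n-2j)}$. Therefore
$$a_\xi/P'(\xi)=\varepsilon^n(-1)^jq^{\binom n2+j^2-jn}.$$
Substitution in (11) proves the lemma. ∎

## 6. Proof of the Theorem

Fix $i\in\{0,1\}$ and put $f=\operatorname{Int}-\partial_i\!\operatorname{Den}$. This function on marked bases is locally constant and $\mathrm U(\mathbb V)$-invariant. It vanishes if some basis vector has norm outside $O_0$.

Let $\mathbf z^\flat$ have $m$ marks $Z$. Let $(f^Z,f^Y)$ be the functions $z\mapsto f(\mathbf z^\flat,z)$ for the two marks of $z$. By Lemma 2.1, $\Gamma\cdot E_\Lambda$ is $\eta_m$ if $\Lambda$ carries $\mathbf z^\flat$, and $0$ otherwise. Lemma 2.2 and Propositions 3.1, 4.1 and 5.1 now show that $f^Z$ and $f^Y$ extend to Schwartz functions with
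$$q^k\widehat{f^Z}+f^Y=\eta_m\sum_{\substack{\Lambda\text{ of type }h\\ \text{carrying }\mathbf z^\flat}}1_{\Lambda^\sharp}.\tag{12}$$
In particular, $\widehat{f^Z}$ is supported on $Q^{-1}(O_0)$.

Below, $j$ runs from $0$ to the Witt index of $\mathbb V$, and $\Lambda_j\subset\mathbb V$ is a vertex lattice of type $2j$. The matrix $N_{j'}(\Lambda_j)$, with marks $Z$, is unitriangular. So is the matrix $N_{j'}(\Lambda_j^\sharp)$, with marks $Y$.

**Step 1: all marks $Z$.** This is a form of the uncertainty principle of [LZ, LL]. Here $f$ is a function on lattices that vanishes on nonintegral ones. Choose constants $b^i_{j,n}$ so that $f_0=f-\sum_jb^i_{j,n}N_j$ vanishes on all vertex lattices.

Suppose $f_0\ne0$, and take $L$ of maximal volume with $f_0(L)\ne0$. Then $L$ is integral and is not a vertex lattice. If $Q(L^\sharp)\subset O_0$, then $(L^\sharp,L^\sharp)\subset\pi^{-1}O$, so $\pi L^\sharp\subset L$, which is excluded. Hence there is a primitive $w\in L^\sharp$ with $Q(w)\notin O_0$.

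Put $L^\flat=L\cap w^\perp$ and $g(x)=f_0(L^\flat+Ox)$. This is a nonzero Schwartz function. Its Fourier transform is supported on $Q^{-1}(O_0)$, because this holds for $f^Z$ and for each $1_\Lambda$.

By maximality, $g(x)=0$ unless $(x,w)\in O$. So $\hat g$ is invariant under translation by $w$. If $\hat g(y)\ne0$, we get
$$2Q(w)=Q(y+w)+Q(y-w)-2Q(y)\in O_0,$$
a contradiction. Thus $f_0=0$.

**Step 2: arbitrary marks.** Suppose that $f=\sum_jb^i_{j,m+1}N_j$ on bases with $m+1$ marks $Z$. Insert this in (12), and use $\hat1_\Lambda=q^{-j}1_{\Lambda^\sharp}$ for $\Lambda$ of type $2j$. We find $f=\sum_jb^i_{j,m}N_j$ on bases with $m$ marks $Z$, where
$$b^i_{j,m}+q^{k-j}b^i_{j,m+1}=\begin{cases}\eta_m&j=k,\\0&j\ne k.\end{cases}\tag{13}$$
This holds first when the vectors other than one $Y$-marked vector span a nondegenerate space. It then holds for all bases by local constancy. It remains to find one value $b^1_{j,m}$ for each $j$.

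**Step 3: $j\le k$.** Evaluate at $\Lambda_j$ with marks $Z$. Modulo $\pi$, the form on $\mathsf T\oplus H_1^s$ has rank $n-h$. The form on $\Lambda_j$ has larger rank if $j<k$. If $j=k$, it has the same rank and the other discriminant. So $\Lambda_j$ does not embed in $\mathsf T\oplus H_1^s$, and $\partial_1\!\operatorname{Den}(\Lambda_j)=0$.

For $j<k$, no lattice $M$ of type $h$ contains $\Lambda_j$, so $\operatorname{Int}(\Lambda_j)=0$. By triangularity $b^1_{j,n}=0$. By (13), $b^1_{j,m}=0$ for all $m$.

The case $j=k$ occurs only if $h<n$, and then $b^1_{k,n}=\operatorname{Int}(\Lambda_k)$. Over the intersection of the $n$ divisors, $\mathcal E\otimes\Lambda_k\to X$ is an isogeny of height zero, hence an isomorphism. By Lemma 2.1(2), this intersection is exactly $E_{\Lambda_k}$.

By (2), $\operatorname{Int}(\Lambda_k)$ is the degree of the top Chern class of $\mathcal L_Z^{\oplus n}/(\mathcal L_Z\otimes\mathcal L_Y)$. With $a=c_1(\mathcal L_Z)$ and $b=c_1(\mathcal L_Y)$, this class is $\sum_{m=0}^{n-1}a^m(-b)^{n-1-m}$. By Lemma 2.1(3),
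$$b^1_{k,n}=\sum_{m=h}^{n-1}(-1)^m=\kappa_n .$$
Since $\kappa_m+\kappa_{m+1}=\eta_m$, formula (13) gives $b^1_{k,m}=\kappa_m$ for all $m$.

**Step 4: $j>k$.** Evaluate at $\Lambda_j^\sharp$ with marks $Y$. No $M^\sharp$ contains $\Lambda^\sharp_j$, so $\operatorname{Int}(\Lambda_j^\sharp)=0$.

The alternating form $\pi(\ ,\ )$ modulo $\pi$ has rank $2j$ on $\Lambda_j^\sharp$, and rank $2k$ on $(\mathsf T\oplus H_0^s)^\sharp$. So $\partial_0\!\operatorname{Den}(\Lambda_j^\sharp)=0$ as well. By triangularity, $b^0_{j,0}=0$ for all $j>k$.

Lemma 5.2 then gives $b^1_{j,0}=c_j(n)$. By (13),
$$b^1_{j,m}=(-q^{j-k})^mc_j(n)=c_j(n-m).$$
This proves the Theorem. ∎
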